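\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\renewenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }
{\ \rule{0.5em}{0.5em}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[On optimal transport in quotients of compact Lie groups]
{On optimal transport in Riemannian quotients\\ of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the base of a Riemannian submersion from a compact Lie group with a bi-invariant metric. We prove that the optimal transport map for the squared distance on $M$ between any two smooth positive densities is a smooth diffeomorphism, and that it sends no point to its cut locus. For densities that are only bounded away from zero and infinity, the optimal map is a bi-H\"older homeomorphism. This applies to all compact symmetric spaces, of any rank, to all compact normal homogeneous manifolds, to all $\delta$-homogeneous manifolds of positive Euler characteristic, and to biquotients, among them the exotic sphere of Gromoll and Meyer. As a consequence, every diffeomorphism of such a manifold has a smooth polar factorization.

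\vspace{2mm}
\noindent Key words and phrases: normal homogeneous Riemannian manifolds, $\delta$-homogeneous manifolds, symmetric spaces, biquotients, Riemannian submersion, Killing vector fields, cut locus, optimal transport, Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The oldest source of compact manifolds of non-negative sectional curvature is a compact Lie group with a bi-invariant metric. The supply of its quotients has grown step by step. After the \textit{symmetric} and the \textit{normal homogeneous} spaces came the deformations of J.~Cheeger \cite{Ch} and the \textit{biquotients}, which include the exotic sphere of D.~Gromoll and W.~Meyer \cite{GM}; see the survey \cite{Zi}.

V.N.~Berestovskii and C.P.~Plaut \cite{BP} approached such spaces from the metric side. They called a space \textit{$\delta$-homogeneous} if each point can be sent to any other point by an isometry that moves no point farther. V.N.~Berestovskii and Yu.G.~Nikonorov \cite{BN} proved that a compact Riemannian manifold has this property exactly when it is the image of its connected isometry group, with a bi-invariant Finsler metric, under a natural submetry. They placed these manifolds between the normal homogeneous and the \textit{geodesic orbit} ones, and found the first examples that are not normal. The case of positive Euler characteristic was completed in \cite{BNN}. For a recent classification of geodesic orbit metrics of compact simple groups see \cite{CCYZ}.

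In all these constructions the quotient inherits from the group the sign of the curvature. One wants to know how much more it inherits. A severe test is given by Monge's problem, in which a whole distribution of mass is moved to another one with the least mean square displacement. The optimal map exists and is unique on every compact Riemannian manifold \cite{Br,Mc}, but for smooth positive densities it need not even be continuous. G.~Loeper \cite{Lo1} showed that continuity requires the curvature condition of X.-N.~Ma, N.~Trudinger and X.-J.~Wang \cite{MTW,TW}. This condition implies non-negative sectional curvature, but positive curvature does not imply it \cite{Kim}. A second necessary condition is the convexity of the injectivity domains \cite{FRV1}. Smoothness meets one more obstacle: the optimal map has to stay away from the conjugate points, where the equation of the problem is singular.

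Smoothness has therefore been established for one family of manifolds at a time, starting from the Euclidean theory of L.~Caffarelli \cite{Ca}. The list consists of flat tori \cite{Co}, round spheres \cite{DL,Lo2}, the other compact symmetric spaces of rank one and further quotients of spheres \cite{KM,DR}, certain nearly spherical manifolds and manifolds with nonfocal cut locus \cite{DG,LV}, and products of round spheres \cite{FKM2}. N.~Lebedeva, A.~Petrunin and V.~Zolotov \cite{LPZ} discovered that both necessary conditions hold for all quotients of compact Lie groups. They used the representation of such a group as a quotient of a Hilbert space, due to C.-L.~Terng and G.~Thorbergsson \cite{TT}. To our knowledge, smoothness has remained open for these spaces, even for the group $SU(3)$.

The present paper settles this problem. Call a manifold \textit{subnormal} if it is the base of a Riemannian submersion from a compact Lie group with a bi-invariant metric. \textit{On every subnormal manifold the optimal map between smooth positive densities is a smooth diffeomorphism that avoids the cut locus} (Theorem \ref{smooth}). \textit{If the densities are only bounded away from zero and infinity, it is a bi-H\"older homeomorphism} (Theorem \ref{holder}). There are no assumptions on the rank, on the shape of the cut locus, or on the closeness of the two densities.

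Section 2 contains the definitions and two known theorems.

In Section 3 we show that the subnormal manifolds include all compact $\delta$-homogeneous manifolds of positive Euler characteristic (Proposition \ref{delta}). In particular, for the non-normal examples of \cite{BN} the Finsler metric on the group can be traded for a Riemannian one on a larger group.

In Section 4 we lift gradient maps through a Riemannian submersion. This reduces the problem to one equation of Monge--Amp\`ere type on the group. Submersions were first used in this subject by Y.-H.~Kim and R.~McCann \cite{KM}.

In Section 5 the equation is written in terms of the Lie algebra. Two concavity properties of its coefficients follow from the classical expansions of the cotangent and the sine.

Section 6 contains the main step. We differentiate the equation along Killing vector fields and apply the maximum principle to convex $\Ad$-invariant functions of the gradient. This keeps the transport at a definite distance from the conjugate locus (Proposition \ref{away}). After that, an estimate of Pogorelov type, in the manner of \cite{TW}, bounds the second derivatives (Proposition \ref{second}).

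In Section 7 we prove Theorem \ref{smooth} by the continuity method.

In Section 8 we prove Theorem \ref{holder}. Here the transport is lifted to a high power of the group, a finite-dimensional substitute for the Hilbert space of \cite{TT}. All displacements then become small, and the local theorem of A.~Figalli, Y.-H.~Kim and R.~McCann \cite{FKM1} applies.

Section 9 gives some consequences and two open questions.

\section{Preliminaries}

All Riemannian manifolds are $C^\infty$-smooth, connected, compact and without boundary, except for the fibers of submersions, which may be disconnected. We denote by $\rho$ the inner metric and put $c=\rho^2/2$. A \textit{density} on $M$ is a non-negative function with integral $1$ with respect to the Riemannian volume. The symbol $\Jac$ stands for the absolute value of the Jacobian determinant.

\begin{definition}
A Borel map $T:M\to M$ is {\it optimal} from a density $f$ to a density $h$ if it pushes $f\,d\vol$ forward to $h\,d\vol$ and minimizes $\int_M c(x,T(x))f(x)\,d\vol$ among all such maps.
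\end{definition}

\begin{theorem}[McCann \cite{Mc}]\label{mccann}
For any two densities $f$ and $h$ an optimal map exists and is unique almost everywhere with respect to $f\,d\vol$. Its cost is minimal also among all measures on $M\times M$ with marginals $f\,d\vol$ and $h\,d\vol$. The optimal map from $h$ to $f$ is its inverse almost everywhere.
\end{theorem}

Let $v\in T_xM$ lie in the injectivity domain, so that the geodesic $\exp_x(tv)$ is minimizing beyond $t=1$. We denote by $j(v)$ the Jacobian of $\exp_x$ at $v$, and by $A(v)$ the Hessian at $x$ of the function $c(\cdot,\exp_xv)$. The \textit{weak Ma--Trudinger--Wang condition} says that the second derivative of $v\mapsto\langle A(v)\xi,\xi\rangle$ in any direction orthogonal to $\xi$ is non-positive.

A bounded open convex set with smooth boundary is \textit{strongly convex} if its boundary has positive definite second fundamental form. We need the following case of \cite[Theorem 2.1]{FKM1}.

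\begin{theorem}[Figalli--Kim--McCann \cite{FKM1}]\label{fkm}
Let $U,V$ be open subsets of a Riemannian manifold whose closures lie in one coordinate chart. Suppose that $c$ is smooth near $\overline U\times\overline V$ and satisfies the weak Ma--Trudinger--Wang condition there. Suppose also that the sets $\exp_x^{-1}(V)$ and $\exp_y^{-1}(U)$, taken in the injectivity domains, are strongly convex for all $x\in\overline U$, $y\in\overline V$. Let $f^+$, $f^-$ be densities on $U$, $V$ respectively, and let $U'\subset U$ be open. If $f^+(x)/f^-(y)$ is bounded on $U\times V$ and $f^-(y)/f^+(x)$ is bounded on $U'\times V$, then the optimal map from $f^+$ to $f^-$ is locally H\"older continuous on $U'$.
\end{theorem}

\section{Subnormal and $\delta$-homogeneous manifolds}

\begin{definition}
A Riemannian manifold $M$ is {\it subnormal} if there is a smooth Riemannian submersion $\pi:G\to M$, where $G$ is a compact connected Lie group with a bi-invariant Riemannian metric.
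\end{definition}

We do not require that $M$ be homogeneous or that the fibers be orbits of a group. For submersions of the latter, non-orbital kind see \cite{KS}.

\begin{example}
Compact normal homogeneous manifolds are subnormal. Among them are the compact symmetric spaces and the Stiefel and flag manifolds with their normal metrics. Biquotients with the metrics induced by bi-invariant ones are subnormal as well.
\end{example}

Let a compact connected Lie group $K$ with a bi-invariant metric act by isometries on $M$. For a covector $\xi$ at $x\in M$ let $\xi_K$ be the linear form $Z\mapsto\xi(Z(x))$ on the Lie algebra of $K$. The \textit{Cheeger deformation} \cite{Ch} of $M$ is the metric in which the squared length of $\xi$ equals $|\xi|^2+|\xi_K|^2$.

\begin{prop}\label{class}
The class of subnormal manifolds is closed under direct metric products, under passing to the base of a Riemannian submersion, and under Cheeger deformations.
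\end{prop}

\begin{proof}
The first two statements are clear. Consider the action map $K\times M\to M$. The adjoint of its differential sends a covector $\xi$ to a covector of squared length $|\xi_K|^2+|\xi|^2$. So this map is a Riemannian submersion onto the deformed metric, and the third statement follows from the first two.
\end{proof}

\begin{prop}\label{delta}
Every compact $\delta$-homogeneous Riemannian manifold of positive Euler characteristic is subnormal.
\end{prop}

\begin{proof}
The universal covering of such a manifold is a product of compact indecomposable $\delta$-homogeneous manifolds of positive Euler characteristic \cite[Sections 3, 4, 7]{BN}. By Proposition \ref{class} it suffices to consider one factor.

According to \cite[Sections 12--14]{BN}, a factor that is not normal is one of the spaces $K/H=SO(2l+1)/U(l)$ or $Sp(l)/U(1)\cdot Sp(l-1)$; by \cite{BNN} only the second series is really needed. Its metric $\mu_{x_1,x_2}$ is obtained from a fixed $K$-normal metric by multiplying it by $x_1$ and $x_2$ on the two isotropy summands, and $x_1<x_2\le2x_1$. The metric $\mu_{1,1}$ is $K$-normal and the metric $\mu_{1,2}$ is symmetric \cite[Section 8]{BN}. We have
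$$
\Bigl(\frac1{x_1},\frac1{x_2}\Bigr)=s\,(1,1)+t\,\Bigl(1,\frac12\Bigr),\qquad
s=\frac2{x_2}-\frac1{x_1}\ge0,\quad t=\frac2{x_1}-\frac2{x_2}>0.
$$
Thus $\mu_{x_1,x_2}$ is either symmetric or a Cheeger deformation of a symmetric metric along $K$. It remains to apply Proposition \ref{class}.
\end{proof}

\section{General properties of gradient maps}

For $\varphi\in C^2(M)$ we put $T_t(x)=\exp_x(t\nabla\varphi(x))$ and $T=T_1$.

\begin{definition}
The function $\varphi$ is {\it admissible} if the differential of $T_t$ is invertible at every point for every $t\in[0,1]$.
\end{definition}

Admissible functions form an open subset of $C^2(M)$. The next lemma is standard, and we recall its proof.

\begin{lemma}\label{adm}
Let $\varphi$ be admissible. Then all $T_t$, $0\le t\le1$, are diffeomorphisms, and $\nabla\varphi(x)$ lies in the injectivity domain at $x$ for all $x$. The map $T$ is optimal from any density to its image. Moreover,
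\begin{equation}\label{jac}
\Jac T=j(\nabla\varphi)\det\bigl(\nabla^2\varphi+A(\nabla\varphi)\bigr),\qquad \nabla^2\varphi+A(\nabla\varphi)>0.
\end{equation}
\end{lemma}

\begin{proof}
For some $\varepsilon>0$ the maps $T_t$, $0\le t\le1+\varepsilon$, are local diffeomorphisms. They are coverings homotopic to the identity, hence diffeomorphisms. Define a function $u$ by
$$
u(t,T_t(x))=\varphi(x)+t|\nabla\varphi(x)|^2/2 .
$$
By the Gauss lemma, $\nabla u(t,T_t(x))=\partial_tT_t(x)$, and therefore $\partial_tu+|\nabla u|^2/2=0$. Along any curve $\sigma$ we get $\frac d{dt}u(t,\sigma(t))\le|\dot\sigma|^2/2$. Hence
\begin{equation}\label{hopf}
u(t,y)\le\varphi(z)+c(z,y)/t\qquad\text{for all }y,z\in M,\quad 0<t\le 1+\varepsilon.
\end{equation}
Taking $z=x$ and $y=T_t(x)$, we see that $t|\nabla\varphi(x)|\le\rho(x,T_t(x))$. So the geodesic $T_t(x)$ is minimizing up to $t=1+\varepsilon$, and \eqref{hopf} is an equality for these $z$ and $y$.

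For $t=1$ this says that $c(z,y)\ge u(1,y)-\varphi(z)$, with equality on the graph of $T$. Integration gives the optimality of $T$. Also, the function $\varphi+c(\cdot,T(x))$ has a minimum at $x$, so its Hessian $\nabla^2\varphi+A(\nabla\varphi)$ is non-negative there. The differential of $T$ is the composition of this Hessian with the differential of $\exp_x$ \cite{CMS}, and it is invertible. This proves \eqref{jac}.
\end{proof}

Now let $\pi:N\to M$ be a Riemannian submersion, and let $\mathcal H$ be the mean curvature vector field of its fibers (the trace of their second fundamental form). The horizontal lifts $\tilde\gamma$ of a geodesic $\gamma:[0,1]\to M$ define a diffeomorphism of the fiber over $\gamma(0)$ onto the fiber over $\gamma(1)$, the \textit{holonomy} along $\gamma$. By the first variation formula for the volume, its Jacobian at $\tilde\gamma(0)$ is
\begin{equation}\label{hol}
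\exp\Bigl(-\int_0^1\langle\mathcal H,\tilde\gamma'(t)\rangle\,dt\Bigr).
\end{equation}

\begin{lemma}\label{lift}
Let $\varphi\in C^2(M)$, and let $\tilde T_t$ be the maps associated with $\tilde\varphi=\varphi\circ\pi$. Then $\pi\circ\tilde T_t=T_t\circ\pi$, and $\tilde\varphi$ is admissible if and only if $\varphi$ is. In this case
$$
\log\Jac\tilde T_1(x)=\log\Jac T_1(\pi(x))-\int_0^1\langle\mathcal H,\partial_t\tilde T_t(x)\rangle\,dt .
$$
\end{lemma}

\begin{proof}
The field $\nabla\tilde\varphi$ is the horizontal lift of $\nabla\varphi$. So $\tilde T_t$ covers $T_t$ and acts on each fiber as a holonomy. The differential of $\tilde T_t$ is block triangular with respect to the vertical and horizontal subspaces. Its diagonal blocks are the differential of this holonomy and the differential of $T_t$. Now use \eqref{hol}.
\end{proof}

\section{Calculations in a compact Lie group}

Let $G$ be a compact connected Lie group of dimension $n$ with a bi-invariant metric, and let $\mathfrak g$ be its Lie algebra. We identify all tangent spaces with $\mathfrak g$ by left translations. An orthonormal basis $X_1,\dots,X_n$ of $\mathfrak g$ is regarded as a set of left-invariant vector fields. The gradient and the Hessian of a function $u$ then have the components
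$$
X_iu\qquad\text{and}\qquad\tfrac12(X_iX_k+X_kX_i)u .
$$
If $p=\nabla\varphi:G\to\mathfrak g$, then $\langle[p,\xi],\eta\rangle=\langle p,[\xi,\eta]\rangle$ shows that the derivative of $p$ along $\xi\in\mathfrak g$ is
\begin{equation}\label{dp}
\xi p=(\nabla^2\varphi)\xi+\tfrac12[p,\xi].
\end{equation}

For $p\in\mathfrak g$ let $\Theta=\Theta(p)=\frac{\sqrt{-1}}2\ad p$. This is a Hermitian operator on $\mathfrak g\otimes\mathbb C$, linear in $p$. Put
$$
\mathcal D=\{p\in\mathfrak g:\ \|\Theta(p)\|<\pi\}.
$$
The set $\mathcal D$ is open, convex and $\Ad(G)$-invariant. It consists of those $p$ for which the geodesic $e^{tp}$, $0\le t\le1$, has no points conjugate to the unit. On $\mathcal D$ we define
$$
A(p)=\Theta\cot\Theta,\qquad a(p)=\tr\bigl(I-A(p)\bigr),\qquad \chi(p)=-\log\det\frac{\sin\Theta}{\Theta}.
$$
Lemma \ref{form} will show that this $A$ agrees with the one from Section 2. The operator $A(p)$ is real and symmetric, $A(p)\le I$, and $A(p)p=p$. The functions $a$ and $\chi$ are non-negative and $\Ad(G)$-invariant, and they tend to $+\infty$ at the boundary of $\mathcal D$.

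\begin{lemma}\label{conc}
On $\mathcal D$ the function $p\mapsto\langle A(p)\xi,\xi\rangle$ is concave for every $\xi\in\mathfrak g$, and the function $\chi$ is convex. Moreover, $|\chi'|\le C(1+a)$ with a constant $C$ depending only on $G$.
\end{lemma}

\begin{proof}
The expansions of the cotangent and the sine give
\begin{gather*}
A=I-\sum_{k\ge1}\Bigl(\bigl(I-\tfrac{\Theta}{k\pi}\bigr)^{-1}+\bigl(I+\tfrac{\Theta}{k\pi}\bigr)^{-1}-2I\Bigr),\\
\chi=-\sum_{k\ge1}\Bigl(\log\det\bigl(I-\tfrac{\Theta}{k\pi}\bigr)+\log\det\bigl(I+\tfrac{\Theta}{k\pi}\bigr)\Bigr).
\end{gather*}
The operators $I\pm\Theta/(k\pi)$ are positive definite and affine in $p$. On positive definite Hermitian operators, $P\mapsto\langle P^{-1}\xi,\xi\rangle$ is convex and $P\mapsto\log\det P$ is concave. This proves the first two statements.

Next, $\chi'(p)\eta=\tr\bigl((\Theta^{-1}-\cot\Theta)\,\Theta(\eta)\bigr)$, where the function $\theta^{-1}-\cot\theta$ is extended by zero at $\theta=0$. For $|\theta|<\pi$ we have $|\theta^{-1}-\cot\theta|\le1+(1-\theta\cot\theta)$, as one sees by treating $|\theta|\le1$ and $|\theta|\ge1$ separately. The last statement follows.
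\end{proof}

\begin{lemma}\label{form}
Let $\varphi\in C^2(G)$ and $p=\nabla\varphi$. The function $\varphi$ is admissible if and only if at every point
$$
p\in\mathcal D\qquad\text{and}\qquad w:=\nabla^2\varphi+A(p)>0 .
$$
In this case $\log\Jac T=\log\det w-\chi(p)$. On the injectivity domain, $A(p)$ is the Hessian of $c(\cdot,xe^p)$ at $x$. In particular, $G$ satisfies the weak Ma--Trudinger--Wang condition.
\end{lemma}

\begin{proof}
We have $T(x)=xe^{p(x)}$. If $p(x)\in\mathcal D$, the formula for the differential of the exponential map gives
$$
dT(\xi)=e^{-\ad p}\xi+\frac{1-e^{-\ad p}}{\ad p}\,\xi p
=\frac{1-e^{-\ad p}}{\ad p}\Bigl(\xi p+\frac{\ad p}{e^{\ad p}-1}\,\xi\Bigr).
$$
Here $\ad p/(e^{\ad p}-1)=A(p)-\frac12\ad p$. So by \eqref{dp} the expression in parentheses equals $w\xi$. The determinant of the first factor is $e^{-\chi(p)}$.

This computation is local. For $\varphi=-c(\cdot,y)$ the map $T$ is constant off the cut locus of $y$, so $w=0$ there. This identifies $A$, and the weak Ma--Trudinger--Wang condition follows from Lemma \ref{conc}.

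If $\varphi$ is admissible, then $p\in\mathcal D$ and $w>0$ by Lemma \ref{adm}. Conversely, under these conditions $tp\in\mathcal D$ for $t\in[0,1]$, and by concavity
$$
t\nabla^2\varphi+A(tp)\ge tw+(1-t)I>0 .
$$
Hence the differential of $T_t$ is invertible.
\end{proof}

\section{A priori estimates}\label{est}

Throughout this section $\varphi\in C^4(G)$ is an admissible function, $p=\nabla\varphi$ satisfies $|p|\le\Lambda$, and
\begin{equation}\label{MA}
\log\det w-\chi(p)=\psi(x,p).
\end{equation}
Here $\psi$ is a given function of class $C^2$ on $G\times\{p\in\mathfrak g:|p|\le\Lambda\}$, and its norms are taken on this set.

The linearization of \eqref{MA} at $\varphi$ is the elliptic operator
$$
Lu=\tr\Bigl(w^{-1}\bigl(\nabla^2u+A'(p)\nabla u\bigr)\Bigr)-\chi'(p)\nabla u-\psi_p(x,p)\nabla u .
$$
It has no term of order zero, so $Lu\le0$ at a maximum point of $u$. Its first order coefficients blow up near the boundary of $\mathcal D$, but we shall never have to estimate them.

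For $Z\in\mathfrak g$ let $Z^r$ be the corresponding right-invariant vector field, the Killing field that generates left translations. It commutes with all $X_i$, hence with $\nabla$ and $\nabla^2$. Put $E=|p|^2/2$.

\begin{lemma}\label{barrier}
There is a constant $C$, depending only on $G$, $\Lambda$ and $\|\psi\|_{C^1}$, such that
\begin{align}
LE&\ge\tr w+\tr w^{-1}+2a(p)-C,\label{LE}\\
L\bigl(\chi(p)\bigr)&\ge-C\bigl(1+a(p)\bigr).\label{Lchi}
\end{align}
\end{lemma}

\begin{proof}
Let $q(x)=\Ad(x)p(x)$, so that $Z^r\varphi=\langle q,Z\rangle$. Applying $Z^r$ to \eqref{MA}, we get
$$
L(Z^r\varphi)=(Z^r\psi)(x,p),
$$
where on the right $Z^r$ acts on the first argument only. Therefore $|Lq|\le C$.

For an $\Ad(G)$-invariant smooth function $\kappa$ on $\mathcal D$ we have $\kappa(p)=\kappa(q)$. By the chain rule,
\begin{equation}\label{chain}
L\bigl(\kappa(p)\bigr)=\kappa'(q)Lq+\sum_{i,k}(w^{-1})_{ik}\,\kappa''(q)(X_iq,X_kq).
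\end{equation}
For $\kappa=\chi$ the last sum is non-negative, and Lemma \ref{conc} gives \eqref{Lchi}.

For $\kappa(p)=|p|^2/2$ we compute this sum. By \eqref{dp},
$$
\xi q=\Ad(x)\bigl(\xi p+[\xi,p]\bigr)=\Ad(x)(w-R)\xi,\qquad\text{where }R=A(p)+\tfrac12\ad p .
$$
Here $\tr R=\tr A=n-a(p)$ and
$$
R^{\mathsf T}R=\Theta^2\cot^2\Theta+\Theta^2=\Theta^2/\sin^2\Theta\ge I .
$$
So the sum in \eqref{chain} equals
\begin{align*}
\tr\bigl((w-R)w^{-1}(w-R)^{\mathsf T}\bigr)&=\tr w-2\tr R+\tr\bigl(w^{-1}R^{\mathsf T}R\bigr)\\
&\ge\tr w+\tr w^{-1}+2a(p)-2n .
\end{align*}
This proves \eqref{LE}.
\end{proof}

\begin{prop}\label{away}
The values of $p$ lie in a compact subset of $\mathcal D$ that depends only on $G$, $\Lambda$ and a bound for $\|\psi\|_{C^1}$.
\end{prop}

\begin{proof}
Let $C>0$ be the constant from Lemma \ref{barrier}, and let $x_0$ be a maximum point of $\chi(p)+CE$. At this point
$$
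0\ge-C(1+a(p))+C(2a(p)-C),
$$
that is, $a(p(x_0))\le1+C$. The set $\{p\in\mathcal D: a(p)\le1+C,\ |p|\le\Lambda\}$ is compact, so $\chi\le C'$ on it for some constant $C'$. Hence $\chi(p)\le C'+C\Lambda^2/2$ everywhere on $G$. Together with $|p|\le\Lambda$, this inequality defines a compact subset of $\mathcal D$.
\end{proof}

\begin{prop}\label{second}
There is a constant $C$, depending only on $G$, $\Lambda$ and a bound for $\|\psi\|_{C^2}$, such that $C^{-1}I\le w\le CI$ and $|\nabla^2\varphi|\le C$.
\end{prop}

\begin{proof}
The letter $C$ denotes various constants of the stated kind. By Proposition \ref{away}, the functions $A$, $\chi$ and their derivatives up to order two are bounded at all values of $p$. By \eqref{MA}, $C^{-1}\le\det w\le C$. So it suffices to bound from above the function
$$
Q=\Delta\varphi+n=\tr w+a(p).
$$
We have $C^{-1}\le\tr w\le Q\le\tr w+C$. Consequently $|\nabla^2\varphi|\le CQ$, and $|X_kp|\le CQ$ by \eqref{dp}.

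{\bf Step 1.} Let a dot denote the derivative along $X_k^r$. Then
$$
\ddot w=\nabla^2\ddot\varphi+A'(p)\nabla\ddot\varphi+A''(p)(\dot p,\dot p).
$$
Differentiating \eqref{MA} twice, we obtain
$$
L\ddot\varphi\ge\tr\bigl(w^{-1}\dot w\,w^{-1}\dot w\bigr)-\tr\bigl(w^{-1}A''(p)(\dot p,\dot p)\bigr)-C\bigl(1+|\dot p|^2\bigr).
$$
By Lemma \ref{conc}, $A''(p)(\dot p,\dot p)\le0$, so the middle term may be dropped. Now sum over $k$. We have $\Delta=\sum_k(X_k^r)^2=\sum_kX_k^2$, and both $(X_k^r)$ and $(X_k)$ are orthonormal frames. Thus
\begin{equation}\label{LQ}
LQ\ge S-CQ^2,\qquad S=\sum_k\tr\bigl(w^{-1}(X_kw)\,w^{-1}(X_kw)\bigr).
\end{equation}

{\bf Step 2.} Fix a point of $G$ and choose the basis $X_i$ so that $w$ is diagonal at this point, with entries $\lambda_i$. Put $Q_i=X_iQ$. Since $\Delta$ commutes with $X_i$, formula \eqref{dp} gives
$$
Q_i=\sum_kX_kX_kX_i\varphi=\sum_kX_kw_{ki}+e_i,\qquad|e_i|\le CQ .
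$$
Indeed, $X_kX_i\varphi-w_{ki}$ is a smooth function of $p$ alone.

In the sum $S=\sum_{i,k,l}(X_lw_{ik})^2/(\lambda_i\lambda_k)$ we keep only the terms in which $l$ equals $i$ or $k$. This gives
$$
S\ge\sum_i\frac1{\lambda_i}\Bigl(\frac{(X_iw_{ii})^2}{\lambda_i}+2\sum_{k\ne i}\frac{(X_kw_{ki})^2}{\lambda_k}\Bigr).
$$
Since $\lambda_i+\frac12\sum_{k\ne i}\lambda_k\le\frac12(Q+\lambda_i)$, the Cauchy--Schwarz inequality yields
$$
S\ge\sum_i\frac{2(Q_i-e_i)^2}{\lambda_i(Q+\lambda_i)} .
$$
Together with \eqref{LQ}, this implies
\begin{equation}\label{Llog}
L\log Q\ge-CQ+\sum_iB_i,\qquad
B_i=\frac1{\lambda_iQ^2}\Bigl(\frac{2Q}{Q+\lambda_i}(Q_i-e_i)^2-Q_i^2\Bigr).
\end{equation}

{\bf Step 3.} Let $\beta>0$, and consider a maximum point of $\log Q+\beta E$. The constants $C$ below do not depend on $\beta$. By \eqref{dp} and $A(p)p=p$, at this point we have $X_iE=(\lambda_i-1)p_i$. Hence
$$
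Q_i=-\beta Q(\lambda_i-1)p_i .
$$

If $\lambda_i\le Q/2$, then $2Q/(Q+\lambda_i)\ge4/3$. The inequality $\frac43(s-e)^2-s^2\ge-4e^2$, valid for all real $s$ and $e$, gives $B_i\ge-C/\lambda_i$.

If $\lambda_i>Q/2$, then $\lambda_i\ge C^{-1}$, and still $2Q/(Q+\lambda_i)\ge1$. Therefore
$$
B_i\ge-\frac{2|Q_i||e_i|}{\lambda_iQ^2}\ge-C\beta\,\frac{|\lambda_i-1|}{\lambda_i}\ge-C\beta .
$$

Now \eqref{LE}, \eqref{Llog} and $Q\le\tr w+C$ give
$$
0\ge L(\log Q+\beta E)\ge(\beta-C)\bigl(\tr w+\tr w^{-1}\bigr)-C(1+\beta).
$$
Taking $\beta=C+1$, we get a bound for $\tr w$, and so for $Q$, at the maximum point. Since $0\le E\le\Lambda^2/2$, this bounds $Q$ on the whole group.
\end{proof}

\section{On smooth densities}

\begin{theorem}\label{smooth}
Let $M$ be a subnormal manifold, and let $f$, $h$ be positive densities of class $C^{k,\alpha}$, where $k\ge2$ and $0<\alpha<1$. Then the optimal map from $f$ to $h$ is $T=\exp\nabla\varphi$ for an admissible function $\varphi\in C^{k+2,\alpha}(M)$. Thus $T$ is a diffeomorphism of class $C^{k+1,\alpha}$, and $T(x)$ is never in the cut locus of $x$. In particular, $T$ is $C^\infty$-smooth if $f$ and $h$ are.

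The Lipschitz constants of $T$ and $T^{-1}$ are bounded in terms of $M$ and the $C^2$-norms of $\log f$ and $\log h$.
\end{theorem}

\begin{proof}
Put $f_s=(1-s)h+sf$. Let $\Sigma$ be the set of those $s\in[0,1]$ for which the equation
\begin{equation}\label{path}
\log\Jac T+\log h\circ T-\log f_s=0,\qquad T=\exp\nabla\varphi,
\end{equation}
has an admissible solution $\varphi\in C^{2,\alpha}(M)$ with zero mean. By \eqref{jac} the equation is elliptic at admissible functions. By Schauder theory \cite{GT} its admissible solutions belong to $C^{k+2,\alpha}(M)$. The function $\varphi=0$ shows that $0\in\Sigma$.

{\bf The set $\Sigma$ is open.} Replace the right-hand side of \eqref{path} by an unknown constant $\tau$. The linearization with respect to $(\varphi,\tau)$ has the form $(u,\tau)\mapsto\mathcal Lu-\tau$. Here $u$ has zero mean, and $\mathcal L$ is an elliptic operator of second order without a term of order zero. This map into $C^{0,\alpha}(M)$ is Fredholm of index zero.

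If $\mathcal Lu=\tau$, then $\tau=0$, as one sees at a maximum and at a minimum of $u$. Then $u=0$ by the strong maximum principle. So the linearization is invertible, and the implicit function theorem gives admissible solutions $(\varphi,\tau)$ for all nearby $s$. Since $T$ is a diffeomorphism,
$$
1=\int_M(h\circ T)\Jac T\,d\vol=e^\tau\int_Mf_s\,d\vol=e^\tau .
$$
Hence $\tau=0$.

{\bf The set $\Sigma$ is closed.} Let $\pi:G\to M$ be a Riemannian submersion from a compact Lie group with a bi-invariant metric, and let $\varphi$ be an admissible solution of \eqref{path}. By Lemmas \ref{adm}, \ref{lift} and \ref{form}, the function $\tilde\varphi=\varphi\circ\pi$ is admissible, $|\nabla\tilde\varphi|\le\Lambda:=\diam M$, and $\tilde\varphi$ satisfies \eqref{MA} with
$$
\psi(x,p)=\log f_s(\pi(x))-\log h(\pi(xe^p))-\int_0^1\langle\mathcal H(xe^{tp}),p\rangle\,dt .
$$
This formula defines a function of class $C^{k,\alpha}$ on all of $G\times\mathfrak g$. Its norms on $\{|p|\le\Lambda\}$ are bounded uniformly in $s$.

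By Propositions \ref{away} and \ref{second}, the values of $\nabla\tilde\varphi$ lie in a fixed compact subset of $\mathcal D$, the function $\tilde\varphi$ is bounded in $C^2(G)$, and $C^{-1}I\le w\le CI$. So \eqref{MA} is uniformly elliptic at $\tilde\varphi$, and it is concave in the second derivatives. The Evans--Krylov theorem \cite[Theorem 17.14]{GT} and the Schauder estimates bound $\tilde\varphi$ in $C^{k+2,\alpha}(G)$, uniformly in $s$.

If $s_i\in\Sigma$ and $s_i\to s$, then a subsequence of the corresponding solutions converges in $C^3(M)$ to a solution for the parameter $s$. Its lift still satisfies $p\in\mathcal D$ and $w\ge C^{-1}I$. By Lemmas \ref{form} and \ref{lift} the limit is admissible, and $s\in\Sigma$.

Thus $1\in\Sigma$. For $s=1$ equation \eqref{path} says that $T$ pushes $f\,d\vol$ forward to $h\,d\vol$. By Lemma \ref{adm} and Theorem \ref{mccann}, $T$ is the optimal map and avoids the cut locus. Proposition \ref{second} bounds $\nabla^2\varphi$, hence $dT$, in terms of the $C^2$-norms of $\log f$ and $\log h$. The same applies to $T^{-1}$, which is optimal from $h$ to $f$.
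\end{proof}

\section{On bounded densities}

For merely bounded densities the equation cannot be differentiated. Instead we use the freedom in the choice of the group. We supply $G^m$ with the product metric. The differential of the multiplication map
$$
G^m\to G,\qquad(x_1,\dots,x_m)\mapsto x_1\cdots x_m,
$$
is a sum of $m$ linear isometries. So this map is a Riemannian submersion onto $G$ with all distances divided by $\sqrt m$. As $m$ grows, the base shrinks, while the local geometry of $G^m$ stays uniformly controlled.

\begin{lemma}\label{balls}
There is a number $r>0$, depending only on $G$, with the following property. For every $m$ and every $x_0\in G^m$, the balls $U=B(x_0,2r)$ and $V=B(x_0,r)$ in $G^m$ satisfy the geometric hypotheses of Theorem \ref{fkm}.
\end{lemma}

\begin{proof}
Choose $r$ so small that $10r$ is less than the injectivity radius of $G$ and the following holds: for all $y,z\in G$ with $\rho(y,z)\le2r$, the function $p\mapsto\rho^2(ye^p,z)$ has a positive definite Hessian for $|p|\le5r$. This is possible because the Hessian equals $2I$ when $y=z$.

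The injectivity radius of $G^m$ equals that of $G$. So $\overline U$ lies in a normal chart and $c$ is smooth near $\overline U\times\overline V$. The weak Ma--Trudinger--Wang condition holds by Lemma \ref{form}, applied to $G^m$.

Let $y\in\overline U$. On the ball $|p|\le5r$ in the Lie algebra of $G^m$, the function
$$
\rho^2(ye^p,x_0)=\sum_{i=1}^m\rho^2(y_ie^{p_i},x_{0,i})
$$
has a positive definite Hessian. The sets $\exp_y^{-1}(U)$ and $\exp_y^{-1}(V)$ are its non-empty sublevel sets, and they lie in the smaller ball $|p|\le4r$. Hence they are strongly convex.
\end{proof}

\begin{theorem}\label{holder}
Let $M$ be a subnormal manifold, and let $f$, $h$ be densities such that $\log f$ and $\log h$ are bounded. Then the optimal map from $f$ to $h$ coincides almost everywhere with a homeomorphism $T$ of $M$, and both $T$ and $T^{-1}$ are H\"older continuous.
\end{theorem}

\begin{proof}
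Let $M$ be the base of a Riemannian submersion from $G$. Take $r$ from Lemma \ref{balls} and choose $m$ such that $\diam M/\sqrt m<r/2$. Rescaling the metric of $M$ does not change the optimal maps. So we may assume that there is a Riemannian submersion $\pi:G^m\to M$ and that $\diam M<r/2$.

Let $T$ be the optimal map. Choose, in a Borel way, a minimizing geodesic from $x$ to $T(x)$ for each $x$. Let $\tilde T:G^m\to G^m$ act on the fiber over $x$ as the holonomy along this geodesic. Put
$$
\tilde f(y)=\frac{f(\pi(y))}{\vol\bigl(\pi^{-1}(\pi(y))\bigr)},\qquad y\in G^m .
$$
This is a density that projects to $f$. Its conditional measures on the fibers are their normalized volumes, and $\log\tilde f$ is bounded.

By Theorem \ref{mccann}, $T$ is injective outside a null set. By \eqref{hol}, the Jacobians of our holonomies lie between two positive constants. Therefore the image of $\tilde f\,d\vol$ under $\tilde T$ projects to $h\,d\vol$, and its conditional measures are uniformly comparable with the volumes of the fibers. So this image has a density $\tilde h$ with $\log\tilde h$ bounded.

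The map $\tilde T$ has the same cost as $T$. Any coupling of $\tilde f$ and $\tilde h$ projects to a coupling of $f$ and $h$ of no greater cost. Hence $\tilde T$ is optimal. It moves every point by less than $r/2$.

Fix $x_0\in G^m$, take $U$ and $V$ as in Lemma \ref{balls}, and put $U'=B(x_0,r/2)$. Then
$$
U'\subset\tilde T^{-1}(V)\subset U .
$$
Let $f^+$ and $f^-$ be the normalized restrictions of $\tilde f$ to $\tilde T^{-1}(V)$ and of $\tilde h$ to $V$; we extend $f^+$ by zero to $U$. The restriction of $\tilde T$ is optimal from $f^+$ to $f^-$. The ratio $f^+/f^-$ is bounded on $U\times V$, and $f^-/f^+$ is bounded on $U'\times V$. By Theorem \ref{fkm}, $\tilde T$ coincides almost everywhere on $U'$ with a locally H\"older map. Since $x_0$ is arbitrary, $\tilde T$ coincides almost everywhere with a H\"older map $\hat T:G^m\to G^m$.

We have $\pi\circ\hat T=T\circ\pi$ almost everywhere. So the continuous map $\pi\circ\hat T$ is constant on almost every fiber, and therefore on every fiber. It defines a representative of $T$. This representative is H\"older continuous, because any two points of $M$ have preimages at the same distance.

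The same argument applies to the optimal map from $h$ to $f$. The two continuous maps are mutually inverse almost everywhere, hence everywhere.
\end{proof}

\section{Some consequences}

Section 3 and Theorems \ref{smooth} and \ref{holder} give

\begin{corollary}
The conclusions of Theorems \ref{smooth} and \ref{holder} hold for all compact symmetric spaces, all compact normal homogeneous manifolds, all compact $\delta$-homogeneous manifolds of positive Euler characteristic, and all biquotients with the metrics induced by bi-invariant ones. They remain true after any finite sequence of direct metric products, Riemannian submersions and Cheeger deformations.
\end{corollary}

In particular, they hold for every compact connected Lie group with a bi-invariant metric, for all Grassmannians, and for the non-normal metrics on $SO(5)/U(2)$ found in \cite{BN}. They also hold for the exotic $7$-sphere with the metric constructed in \cite{GM}.

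\begin{corollary}
Let $M$ be a subnormal manifold.

1) Every $C^\infty$-diffeomorphism $F$ of $M$ factors as $F=(\exp\nabla\varphi)\circ F_0$, where $\varphi\in C^\infty(M)$ is admissible and $F_0$ is a volume preserving $C^\infty$-diffeomorphism. Both factors are unique.

2) The shortest path between two smooth positive densities in the quadratic Wasserstein metric consists of smooth positive densities.
\end{corollary}

\begin{proof}
1) Apply Theorem \ref{smooth} to the normalized volume and its image under $F$, and put $F_0=T^{-1}\circ F$. In any factorization of this kind the first factor is optimal by Lemma \ref{adm}. So uniqueness follows from Theorem \ref{mccann}.

2) The shortest path consists of the images of the first density under the maps $T_t$ \cite{CMS}. They are diffeomorphisms by Theorem \ref{smooth} and Lemma \ref{adm}.
\end{proof}

\begin{remark}
The theorems do not extend to the naturally reductive, the weakly symmetric or the geodesic orbit manifolds. A Berger sphere with sufficiently long fibers belongs to all three classes and has planes of negative curvature. Hence it carries smooth positive densities with a discontinuous optimal map \cite{Lo1,FRV1}.
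\end{remark}

Proposition \ref{delta} relies on the results of \cite{BN} for positive Euler characteristic. So our theorems do not cover all $\delta$-homogeneous manifolds of zero Euler characteristic. They would do so if the next question had a positive answer.

\begin{question}
Is every compact $\delta$-homogeneous Riemannian manifold subnormal?
\end{question}

In Section \ref{est} the constants depend on the dimension of the group.

\begin{question}
For compact symmetric spaces, can the Lipschitz constant in Theorem \ref{smooth} be bounded independently of the dimension, in terms of the diameter and of bounds for the gradients and Hessians of $\log f$ and $\log h$?
\end{question}

\end{document}
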